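\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Non-birational linear quotients]{Linear quotients which are stably birational but not birational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quotients $V/G$ of the generically free representations $V$ of a group $G$ are all stably birational, by the no-name lemma. We show that the word ``stably'' cannot be omitted, even for representations of the same dimension. For every prime $q\ge 5$ we construct a finite solvable group with $q$ faithful irreducible complex representations which are Galois conjugate and whose quotients are pairwise non-birational.
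\end{abstract}

\maketitle

\section{Introduction}\label{sIntroduction}

Let $G$ be a linear algebraic group over $\CC$ and $V$ a generically free representation. According to the no-name lemma \cite{Bo-Ka}, the stable birational type of $V/G$ depends on $G$ alone. It is a basic question how much stabilization is really needed. Bogomolov, B\"ohning and Graf von Bothmer \cite{BBB} show for the classical groups that, for a large class of $V$, the product $V/G\times\PP^N$ is rational with $N$ linear in the rank. The best conceivable answer, for any group, would be that no stabilization is needed at all:
\begin{quote}
($\ast$) If $V$ and $W$ are generically free representations of $G$ of the same dimension, then $V/G$ and $W/G$ are birational.
\end{quote}

Katsylo \cite{Kat} conjectured the stronger statement that $V$ and $W$ are birational as $G$-varieties, and proved it for $\mathrm{SL}_2$, $\mathrm{PGL}_2$ and the symmetric groups on at most four letters. Reichstein and Youssin \cite{Re-Yo} gave counterexamples to this equivariant form. Their obstruction is an invariant of the action and not of the quotient: it is nontrivial for some abelian groups, all of whose linear quotients are rational. On the other hand, the unramified Brauer group, with which Saltman \cite{Salt} found irrational linear quotients, is a stable invariant and cannot separate $V/G$ from $W/G$. Thus ($\ast$) has remained open, and in their recent survey \cite{Kr-Ts} Kresch and Tschinkel point out that they know no pair of generically free projectivized representations of equal dimension with non-birational quotients.

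We show that ($\ast$) is false.

\begin{theorem}\label{tMain}
Let $q\ge 5$ be a prime, and let $\ell$ be a sufficiently large prime with $\ell\equiv 2 \pmod 3$ and $\ell\equiv 1+q\pmod{q^2}$. There is a finite solvable group $G$ with faithful irreducible representations $V_1,\dots,V_q$ of dimension $\ell^3$, conjugate to one another under $\mathrm{Aut}(\CC)$, such that the complex varieties
\[
V_1/G,\ \dots,\ V_q/G
\]
are pairwise non-birational.
\end{theorem}

The spaces $\PP(V_i\oplus\CC)$ are then examples of the kind asked for in \cite{Kr-Ts}. Moreover, $V_1/G$ is not birational to any variety defined over $\QQ$, although all its conjugates are stably birational to it. The situation for two generically free representations of equal dimension is now as follows.

\begin{center}
\begin{tabular}{|l|l|}\hline
Relation between $V$ and $W$ & Does it always hold? \\ \hline\hline
stably $G$-birational & yes \cite{Bo-Ka} \\ \hline
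$G$-birational & no \cite{Re-Yo} \\ \hline
$V/G$ birational to $W/G$ & no (Theorem \ref{tMain}) \\ \hline
\end{tabular}
\end{center}

\medskip

Two questions are not settled here. Our groups are finite, and we say nothing about ($\ast$) for connected groups. We also do not know whether our quotients are stably rational, so we do not obtain a stably rational linear quotient of positive level.

The plan of the proof is this. The $V_i$ are monomial, and $V_i/G$ is birational to $X_i\times\PP^1$, where $X_i$ is the quotient of a torus by a finite group of affine automorphisms. Since stable invariants are useless, we prove a rigidity theorem: if the lattice of the torus has no short vectors, in a suitable sense, then the function field of $X_i\times\PP^1$ determines the affine variety $X_i$. Hence it determines a crystallographic group, the fundamental group of the smooth locus of $X_i$. Such lattices exist because cyclotomic fields have very many ideal classes. Finally, Galois conjugation multiplies the extension class of the crystallographic group by an integer, and we arrange that this changes the group.

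Several ideas come from elsewhere. Cyclotomic ideal classes entered Noether's problem with Swan \cite{Swan}, and Serre \cite{Serre} used them to give conjugate varieties different fundamental groups. The rigidity proof is a form of the Noether--Fano method, see \cite{Pukh}, and its treatment of $\PP^1$-fibrations is modelled on \cite{Sark}. Equivariant rigidity of toric varieties was studied in \cite{CDK}. Bounding singularities by Frobenius goes back to \cite{Ha-Wa}, and the use of isogenies in Lemma \ref{lGood} is borrowed from generic vanishing on abelian varieties, cf.\ \cite{Hac}.

The paper is arranged as follows. In section \ref{sConstruction} we state the rigidity theorem and deduce Theorem \ref{tMain}. Section \ref{sAdjoints} collects estimates for valuations. The rigidity theorem is proved in section \ref{sTorus} for the torus quotient itself, and in section \ref{sLine} for its product with a line. The count of ideal classes is in Appendix \ref{aClasses}.

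\section{The construction of the representations}\label{sConstruction}

Let $N$ be a lattice of rank $n$ with dual $M$, let $T=N\otimes\CC^*$, and let $\Gamma\subset\GL(N)$ be a finite group. For $0\ne v\in N$ put
\[
P_v=\{u\in M_\RR \mid \langle u,\gamma v\rangle\ge -1 \text{ for all }\gamma\in\Gamma\}.
\]

\begin{definition}\label{dAdmissible}
The pair $(\Gamma,N)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A)] $\Gamma$ is nonabelian of odd order, $N_\QQ$ is irreducible over $\QQ$, and the fixed space of each $\gamma\neq1$ has codimension at least $4$.
\item[(B)] $H^1(\Gamma,M)=0$, and the centralizer of $\Gamma$ in $\GL(N)$ is infinite.
\item[(C)] $12(P_v-P_v)\cap M=\{0\}$ for every $0\neq v\in N$.
\end{itemize}
\end{definition}

A cocycle $\psi\colon\Gamma\to T$ defines an action $\gamma\cdot t=\psi(\gamma)\gamma(t)$ on $T$. We write $X_\psi$ for the quotient. The normalizer of $\Gamma$ in $\GL(N)$ acts on the group $H^1(\Gamma,T)$, and $\Gamma$ itself acts trivially.

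\begin{theorem}\label{tRigid}
Let $(\Gamma,N)$ be admissible. If $X_\psi\times\PP^1$ and $X_{\psi'}\times\PP^1$ are birational, then $X_\psi\simeq X_{\psi'}$, and the classes of $\psi$ and $\psi'$ lie in one orbit of the normalizer of $\Gamma$ in $\GL(N)$.
\end{theorem}

We assume this for the rest of the section. Let $q$ and $\ell$ be as in Theorem \ref{tMain}, and let $\FF$ be the field with $\ell^3$ elements. As $\ell\equiv2\pmod 3$, we have $\FF^*=H_0\times\FF_\ell^*$ with $|H_0|=\ell^2+\ell+1$. Let $C\subset\FF_\ell^*$ be the subgroup of order $q$, and put
\[
H=H_0\times C,\qquad \Gamma=\FF\rtimes H,\qquad \Gamma_1=\FF\rtimes C .
\]
The group $\Gamma$ permutes the set $\FF$ by affine maps.

Let $\zeta$ be a primitive $\ell$-th root of unity and $R=\ZZ[\zeta]$. Fix a nonzero linear form $\chi\colon\FF\to\FF_\ell$. Then $\Gamma_1$ acts on $\QQ(\zeta)$: an element $x\in\FF$ acts as multiplication by $\zeta^{\chi(x)}$, and $c\in C$ as the automorphism $\zeta\mapsto\zeta^c$. Put $B=\QQ(\zeta)^C$. For an ideal $\mathfrak a\subset\mathcal O_B$ prime to $\ell$ we define
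\[
N_1=(1-\zeta)^2\mathfrak aR,\qquad N=\mathrm{Ind}_{\Gamma_1}^\Gamma N_1=\bigoplus_{h\in H_0}hN_1 .
\]
Since $(1-\zeta^c)/(1-\zeta)\equiv c \pmod{1-\zeta}$,
\begin{equation}\label{fWeight}
c\in C\text{ acts on }(1-\zeta)^i\mathfrak aR/(1-\zeta)^{i+1}\mathfrak aR\simeq\FF_\ell\text{ as }c^i .
\end{equation}

\begin{proposition}\label{pAdmissible}
We have $N_\QQ\oplus\QQ\simeq\QQ[\FF]$ and $\mathrm{End}_\Gamma(N)=\mathcal O_B$. If $\ell$ is large, then $(\Gamma,N)$ is admissible for a suitable $\mathfrak a$.
\end{proposition}

\begin{proof}
The nontrivial part of $\QQ[\FF]$ is the sum of pairwise non-isomorphic irreducible rational representations of the group $\FF$, one for each hyperplane of $\FF$. These are permuted simply transitively by $H_0$, and the summand belonging to $\ker\chi$ is the $\Gamma_1$-module $\QQ(\zeta)$. This gives the first isomorphism and the irreducibility of $N_\QQ$, and shows that $\mathrm{End}_\Gamma(N)=\mathrm{End}_{\Gamma_1}(N_1)=\mathcal O_B$.

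An element $\gamma\ne1$ has odd order and fixes at most one point of $\FF$. So its fixed space has codimension at least $2(\ell^3-1)/3$, and (A) holds. The group $H^1(\Gamma,M)=(M_\QQ/M)^\Gamma$ is dual to the group of coinvariants $N_\Gamma=(N_1/(1-\zeta)N_1)_C$, which vanishes by \eqref{fWeight}. As $\mathcal O_B^*$ is infinite for large $\ell$, (B) holds. Condition (C) is Theorem \ref{tClasses}.
\end{proof}

\begin{proposition}\label{pClass}
There is a cocycle $\psi$ with values in the $\ell$-torsion of $T$ such that the classes $a[\psi]$, $a\in C$, lie in pairwise distinct orbits of the normalizer of $\Gamma$ in $\GL(N)$.
\end{proposition}

\begin{proof}
Put $T_1=N_1\otimes\CC^*$. The kernel of $1-\zeta$ on $T_1$ is $(1-\zeta)^{-1}N_1/N_1\simeq\FF_\ell$. On it $\FF$ acts trivially and, by \eqref{fWeight}, $c\in C$ acts as $c$. So for a linear form $\chi'\colon \FF\to\FF_\ell$ independent of $\chi$, the map $(x,c)\mapsto\chi'(x)$ is a cocycle $\Gamma_1\to T_1$. The subgroup $\ker\chi$ acts trivially on $T_1$, and the cocycle restricts to a nonzero homomorphism on it. Hence its class has order $\ell$. Let $\psi$ correspond to it under Shapiro's isomorphism $H^1(\Gamma,T)=H^1(\Gamma_1,T_1)$.

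A unit $u\in\mathcal O_B^*$ multiplies $[\psi]$ by its residue $\bar u\in R/(1-\zeta)=\FF_\ell$. All conjugates of $u$ have the same residue, so $\bar u^{(\ell-1)/q}$ is the residue of the norm of $u$, which is $\pm1$. Since $q^2\nmid\ell-1$, the order of $\bar u$ is prime to $q$.

The order of $\mathrm{Out}(\Gamma)$ is prime to $q$ as well. Indeed, $\FF$ is a normal Sylow subgroup and its complements are conjugate, so each outer class contains an automorphism preserving $H$. Such an automorphism is given by an element of $\GL_{\FF_\ell}(\FF)$ normalizing $H$, hence normalizing the field spanned by $H$. There are $3(\ell^3-1)$ such semilinear maps, so $|\mathrm{Out}(\Gamma)|$ divides $3(\ell-1)/q$.

Now suppose that $\varphi$ normalizes $\Gamma$ and $\varphi[\psi]=a[\psi]$ with $a\in C$. For $b=|\mathrm{Out}(\Gamma)|$ we have $\varphi^b\in\Gamma\cdot\mathcal O_B^*$. Thus $a^b=\bar u$ for a unit $u$, and therefore $a=1$.
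\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Take $N$ and $\psi$ from Propositions \ref{pAdmissible} and \ref{pClass}. Rational representations of finite groups are self-dual, so we may embed $M\oplus\ZZ$ equivariantly in $2\ZZ[\FF]\subset\ZZ[\FF]$ with finite index. Dually we get an equivariant isogeny
\[
\iota\colon(\CC^*)^\FF\to T\times\CC^*
\]
whose kernel contains $\{\pm1\}^\FF$. Define a group of monomial matrices on $V=\CC^\FF$ by
\[
G_\psi=\{(g,\gamma)\in(\CC^*)^\FF\rtimes\Gamma \mid \iota(g)=(\psi(\gamma),1)\}.
\]
This is an extension of $\Gamma$ by $\ker\iota$, so it is finite and solvable. It contains all sign changes and permutes the coordinates transitively, so it is irreducible. Dividing first by $\ker\iota$, we see that $V/G_\psi$ is birational to $X_\psi\times\CC^*$.

Put $G=G_\psi$. For $a\in C$ choose $\sigma_a\in\mathrm{Aut}(\CC)$ with $\sigma_a(\zeta)=\zeta^a$, and let $V_a$ be the representation $g\mapsto\sigma_a(g)$ of $G$. Since $\iota$ is given by monomials, the image of this representation is $G_{a\psi}$. So $V_a/G$ is birational to $X_{a\psi}\times\PP^1$. These $q$ varieties are pairwise non-birational by Theorem \ref{tRigid} and Proposition \ref{pClass}.
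\end{proof}

\section{Adjoint forms and Newton polytopes}\label{sAdjoints}

From now on $(\Gamma,N)$ is any admissible pair, acting on $T$ through a cocycle $\psi$. We write
\[
X=X_\psi,\qquad K=\CC(T),\qquad k=K^\Gamma,\qquad \Omega=\dlog x_1\wedge\dots\wedge\dlog x_n .
\]
By (A), the form $\Omega$ is invariant, $T\to X$ is \'etale in codimension one, and the commutator subgroup $\Gamma'$ has no nonzero invariants in $M_\RR$. A \emph{monomial} is a function $cx^m$ with $c\in\CC^*$ and $m\in M$.

By a \emph{valuation} of a function field over $\CC$ we mean a positive rational multiple of $\mathrm{ord}_E$, where $E$ is a prime divisor on a normal model. We call $\mathrm{ord}_E$ itself \emph{prime}. The restriction of a valuation to a subfield is trivial or again a valuation. For a finite-dimensional space $L$ of functions put $\nu(L)=\min_{f\in L}\nu(f)$. For a nonzero rational $m$-canonical form $\omega$ put
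\[
a_{\mathrm{ord}_E}(\omega)=1+\mathrm{ord}_E(\omega)/m ,
\]
and extend $a_\nu$ homogeneously in $\nu$. Passing to a tensor power of $\omega$ does not change $a_\nu(\omega)$, so we may multiply forms by rational powers of functions. We use three standard facts:
\begin{itemize}
\item $a_\nu(\omega)$ is unchanged when $\nu$ and $\omega$ are lifted to a finite extension;
\item $a_\nu(\omega)\ge0$ if $\omega$ is a wedge product of logarithmic differentials;
\item if $\omega$ is regular on a smooth variety on which the prime valuation $\nu$ has a centre, then $a_\nu(\omega)$ is at least the codimension of the centre.
\end{itemize}

\begin{definition}\label{dAdjoint}
Let $L\neq0$ be a finite-dimensional $\CC$-subspace of a function field and $c>0$ a rational number. A \emph{$c$-adjoint} of $L$ is a pluricanonical form $\omega\neq0$ of this field with
\[
a_\nu(\omega)-c\,\nu(L)\ge1\quad\text{for all prime valuations }\nu .
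\]
\end{definition}

\begin{remark}\label{rRuled}
If the field is $k'(z')$ with $z'$ transcendental over $k'$, and $L\subset k'$, then $L$ has no $c$-adjoint for any $c$. Otherwise the valuations trivial on $k'$ would show that $\PP^1_{k'}$ has a nonzero regular pluricanonical form.
\end{remark}

Valuations of $k$ or $k(z)$ will be extended to $K$ or $K(z)$ without change of notation. A $\Gamma$-semi-invariant form or function has an invariant power, so it may be used to write down adjoints on $k$ or $k(z)$. For a valuation $w$ of $K$ put $A(w)=a_w(\Omega)$. The \emph{vector} $v\in N_\QQ$ of a valuation $\nu$ is defined by $\nu(x^m)=\langle m,v\rangle$. We also write $v$ for the monomial valuation of $K$ with this vector; for $v\neq0$ it has $A(v)=0$.

Newton polytopes are always taken in $M_\RR$, also for subspaces of $\CC[T][y]$. For a $\Gamma$-invariant rational polytope $\Delta$ put
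\[
h_\Delta(v)=-\min_{u\in\Delta}\langle u,v\rangle,\qquad t(\Delta)=\min_{0\ne v\in N}h_\Delta(v).
\]
By irreducibility either $\Delta=\{0\}$, or $0$ is an interior point and $t(\Delta)>0$. If $v$ attains the minimum, then $\Delta\subset t(\Delta)P_v$. So (C) gives
\begin{equation}\label{fThin}
\tfrac{12}{t(\Delta)}(\Delta-\Delta)\cap M=\{0\}\quad\text{if }\Delta\ne\{0\}.
\end{equation}

\begin{remark}\label{rNormalize}
Since $\CC[T]$ is factorial and $H^1(\Gamma,M)=0$, every invariant divisor on $T$ is the divisor of a semi-invariant function. Similarly, let $\Gamma$ act on $y$ by a character, and let $1\in L\subset K(y)^\Gamma$. Write $L=F/f_*$, where $f_*\in F\subset\CC[T][y]$ and the elements of $F$ have no common factor. Each $\gamma$ multiplies all elements of $F$ by one and the same monomial. After multiplying $F$ by a suitable $x^m$, we may therefore assume that $\Gamma$ acts on $F$ by a character. We then call $F$ the \emph{numerator} of $L$. Its Newton polytope is $\Gamma$-invariant. If $L\subset k$, then $F\subset\CC[T]$.
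\end{remark}

The next lemma is the source of all rigidity.

\begin{lemma}\label{lFrobenius}
Let $f\in\CC[T][y]$ have Newton polytope $\Delta$, with $f_0=f|_{y=0}\ne0$. Let $c>0$ satisfy $c(\Delta-\Delta)\cap M=\{0\}$. Let $\nu$ be a valuation of $K(y)$ with vector $v$, and suppose that $\nu(y)>0$ or that $\nu$ is trivial on $\CC(y)$. Then
\[
c\,(\nu(f)-v(f_0))\le a_\nu(\Omega\wedge\dlog y).
\]
In particular, if $f\in\CC[T]$, then $c\,(w(f)-v(f))\le A(w)$ for every valuation $w$ of $K$ with vector $v$.
\end{lemma}

\begin{proof}
Put $\Omega_1=\Omega\wedge\dlog y$, and assume $\nu=\mathrm{ord}_E$. Choose a vertex $m_0$ of the Newton polytope of $f_0$ with $\langle m_0,v\rangle=v(f_0)$. Spread out $f$ and a smooth neighbourhood of the generic point of $E$ over a finitely generated ring. Then reduce to an algebraically closed field of large characteristic $p$, in such a way that the supports of $f$ and $f_0$ and the orders of $f$, $x_i$, $y$, $\Omega_1$ along $E$ are preserved. If $\nu$ is trivial on $\CC(y)$, we also keep $y$ nonconstant on $E$.

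The Cartier operator $\mathcal C$ is additive and $p^{-1}$-linear. It sends $x^my^i\Omega_1$ to $x^{m/p}y^{i/p}\Omega_1$ if $p$ divides $(m,i)$, and to zero otherwise. The same formula in local coordinates along $E$ shows that $a_\nu(\mathcal C\eta)\ge a_\nu(\eta)/p$ for every top form $\eta$.

Put $j=\lfloor cp\rfloor$. The exponents of $x$ in $f^jx^{-jm_0}$ lie in $pc(\Delta-\Delta)$, so only the exponent $0$ is divisible by $p$. Hence
\[
\mathcal C(f^jx^{-jm_0}\Omega_1)=h(y)\,\Omega_1
\]
for a polynomial $h$, and $h(0)\ne0$ because $m_0$ is a vertex. In both cases $\nu(h)=0$. We obtain
\[
p\,a_\nu(\Omega_1)\ge j\,(\nu(f)-v(f_0))+a_\nu(\Omega_1).
\]
Divide by $p$ and let $p\to\infty$. For the last assertion take for $\nu$ the Gauss extension of $w$.
\end{proof}

\begin{lemma}\label{lAge}
If a prime valuation $w$ of $k$ ramifies in $K$, then $A(w)\ge2$. If a prime valuation $\nu$ of $k(z)$ ramifies in $K(z)$, then $a_\nu(\Omega\wedge\dlog y)\ge2$ for every $y\in K(z)\setminus K$.
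\end{lemma}

\begin{proof}
Let $\gamma$ generate the inertia group, of order $e>1$. Choose a uniformizer $\pi$ upstairs with $\gamma\pi=\epsilon\pi$, where $\epsilon$ is a primitive $e$-th root of unity. Let $\Lambda$ be the module of logarithmic $1$-forms of the valuation ring upstairs. Then $\gamma$ acts on $\pi^i\Lambda/\pi^{i+1}\Lambda$ as $\epsilon^i$.

The map $\dlog$ embeds $M\otimes\CC$ equivariantly in $\Lambda$, and an eigenvector with eigenvalue $\epsilon^j$, $0\le j<e$, must lie in $\pi^j\Lambda$. The nonzero exponents come in pairs $j$, $e-j$, and by (A) there are at least two pairs. So the form in question lies in $\pi^{2e}\det\Lambda$. As $\pi$ has value $1/e$, the claim follows.
\end{proof}

\begin{lemma}\label{lBase}
Let $I\subset\CC[T]$ be a finite-dimensional space with invariant Newton polytope $\Delta\ne\{0\}$, and let $t=t(\Delta)$. For a prime valuation $w$ of $k$ with vector $v$ put $\delta_I(w)=A(w)-w(I)/t$. Then
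\[
\delta_I(w)\ge\tfrac{11}{12}A(w)+h_\Delta(v)/t .
\]
If $w$ is not a prime divisor of $X$, then $\delta_I(w)\ge1$, and equality forces $0\ne v\in N$ and $h_\Delta(v)=t$.
\end{lemma}

\begin{proof}
For the first inequality apply Lemma \ref{lFrobenius} and \eqref{fThin} to a general element of $I$. If $A(w)\ge2$, it gives $\delta_I(w)>1$. Otherwise $w$ is unramified by Lemma \ref{lAge}, so it is prime on $K$ and $v\in N$. If $v\ne0$, then $h_\Delta(v)\ge t$. If $v=0$, then $w$ has a centre on $T$, which is a divisor because $A(w)<2$.
\end{proof}

\section{The case of the torus quotient}\label{sTorus}

\begin{proposition}\label{pTorus}
Every birational map $X_\psi\dashrightarrow X_{\psi'}$ is an isomorphism. If there is one, then $[\psi]$ and $[\psi']$ lie in one orbit of the normalizer of $\Gamma$.
\end{proposition}

\begin{proof}
We describe the prime divisors of $X$ in terms of the field $k$ alone. Since $X$ is normal and affine, this recovers the subring $\CC[X]\subset k$.

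Let $1\in L\subset k$ with $2\le\dim L<\infty$. Let $L=I/f_*$ with numerator $I$, of Newton polytope $\Delta$, and put $t=t(\Delta)$. A form on $k$ can be written as $\omega=sf_*^{-c}\,\Omega$ with $s\in k^*\otimes\QQ$, and then
\[
a_w(\omega)-c\,w(L)=A(w)+w(s)-c\,w(I).
\]
On prime divisors of $X$ we have $A(w)=1$ and $w(I)=0$. So by Lemma \ref{lBase} the choice $s=1$ gives a $(1/t)$-adjoint.

Conversely, let $\omega$ be a $c$-adjoint. The prime divisors of $X$ show that a power of $s$ is an invariant Laurent polynomial. Take $v\in N$ with $h_\Delta(v)=t$. It is primitive, and by Lemma \ref{lAge} it defines a prime valuation of $k$. This valuation yields $v(s)+ct\ge1$. But $v(s)\le0$, with equality only if $s$ is constant. Thus $1/t$ is the least $c$ for which $L$ has a $c$-adjoint, and that adjoint is unique up to scalars and powers. Consequently the function $\delta_I$ depends only on the pair $L\subset k$.

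We claim that $w$ is a prime divisor of $X$ if and only if $\delta_I(w)=1$ for all $L$. The condition is clearly necessary. By Lemma \ref{lBase} it remains to find, for a given $0\ne v\in N$, a space $L$ with $h_\Delta(v)>t(\Delta)$.

The centralizer of $\Gamma$ is infinite and acts freely on $N\setminus\{0\}$. So it contains an element $u$ with $u^{-1}v\notin\conv(\Gamma v)$, that is, $v\notin\conv(\Gamma uv)$. Choose $m\in M$ with $\langle m,v\rangle<\langle m,\gamma uv\rangle$ for all $\gamma$. Let $L$ be spanned by $1$ and $\sum_\gamma\gamma(x^m)^{|\Gamma|}$. Then $\Delta$ is a positive multiple of $\conv(\Gamma m)$, and $h_\Delta(v)>h_\Delta(uv)\ge t(\Delta)$. This proves the claim, and with it the first assertion.

By (A) and the Chevalley--Shephard--Todd theorem, the smooth locus of $X_\psi$ is the image of the open set of $T$ on which $\Gamma$ acts freely, and the complement of this set has codimension at least $4$. So the fundamental group of the smooth locus is the extension of $\Gamma$ by $N$ with class
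\[
[\psi]\in H^1(\Gamma,T)=H^2(\Gamma,N).
\]
In this group $N$ is the set of elements with finitely many conjugates. An isomorphism between two such groups therefore restricts to an element of $\GL(N)$, which normalizes $\Gamma$ and carries one class to the other.
\end{proof}

\section{The case of the product with a line}\label{sLine}

We let $\Gamma$ act trivially on a new variable $z$. The goal of this section is

\begin{proposition}\label{pLine}
Let $1\in L\subset k(z)$ be a finite-dimensional space which is not contained in $k$ and generates a field of transcendence degree at least $2$. Then $L$ has a $c$-adjoint for some $c$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tRigid}]
Suppose $k(z)=k'(z')$ with $k'=\CC(X_{\psi'})$, and let $1\in L\subset k'$ generate $k'$. By Remark \ref{rRuled} and Proposition \ref{pLine} we have $L\subset k$. So $k'\subset k$, and by symmetry $k'=k$. Now apply Proposition \ref{pTorus}.
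\end{proof}

Fix $L$ as in Proposition \ref{pLine}. We first treat the situation where a convenient coordinate on the line is given. The remaining work will be to find one.

\begin{lemma}\label{lProduct}
Suppose $K(z)=K(y)$, where $\Gamma$ acts on $y$ by a character. Let the numerator $F\subset\CC[T][y]$ of $L$ have degree $d$ in $y$ and Newton polytope $\Delta$. If $t(\Delta)\le3d$, then $L$ has an adjoint.
\end{lemma}

\begin{proof}
Since $L\not\subset\CC(y)$, we have $t=t(\Delta)>0$. Put $c=\max(2/d,1/t)$, so that $cd\ge2$ and $1\le ct\le6$. We claim that $f_*^{-c}\,\Omega\wedge dy$ is a $c$-adjoint. This means that
\[
S:=a_\nu(\Omega\wedge dy)-c\,\nu(F)\ge1
\]
for all prime valuations $\nu$ of $k(z)$. If $\nu(y)<0$, replacing $y$ by $1/y$ and $F$ by $y^{-d}F$ lowers $S$ by $(cd-2)\nu(1/y)\ge0$. So we may assume $\nu(y)\ge0$.

Choose $y_0\in\CC$ with $\kappa:=\nu(y-y_0)>0$ if this is possible. Otherwise let $y_0$ be general, so that $\kappa=0$. Put $F_0=F|_{y=y_0}\ne0$ and $A'=a_\nu(\Omega\wedge\dlog(y-y_0))$. Lemma \ref{lFrobenius} and \eqref{fThin} give $\nu(F)\le v(F_0)+tA'/12$. Hence
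\[
S\ge\kappa+A'/2-c\,v(F_0).
\]
The group $\Gamma'$ fixes $y$, so the Newton polytope of $F_0$ is $\Gamma'$-invariant and contains $0$. Thus all three summands are nonnegative, and we are done if $A'\ge2$.

If $A'<2$, then $\nu$ is unramified by Lemma \ref{lAge}, so $\kappa\in\ZZ$ and $v\in N$. We may assume $\kappa=0$. Then $F_0$ has Newton polytope $\Delta$, and for $v\ne0$ we get $-c\,v(F_0)\ge ct\ge1$. For $v=0$ the valuation $\nu$ is a prime divisor of $T\times\mathbb A^1$. Then $\nu(F)=0$ and $S=1$.
\end{proof}

Now write $L=F/f_*$, where $F\subset k[z]$ has no common factor and has degree $d\ge1$. We regard the elements of $F$ as binary forms of degree $d$. For polynomials $\theta_1,\theta_2$ of degree at most one in $z$ put $[\theta_1,\theta_2]=\theta_1'\theta_2-\theta_1\theta_2'$. If $\nu$ is a valuation of $K(z)$ whose restriction $w$ to $K$ is nontrivial, we define
\[
r(\nu)=a_\nu(\Omega\wedge dz)-A(w),\qquad g(\nu)=\tfrac2d\,\nu(F)-r(\nu).
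\]

\begin{lemma}\label{lBinary}
\begin{itemize}
\item[(1)] Let $\theta_1,\theta_2$ be a basis of $K+Kz$, and write $f\in F$ as $\sum_jf_j\theta_1^j\theta_2^{d-j}$. Then
\begin{align*}
w([\theta_1,\theta_2])&\ge\nu(\theta_1)+\nu(\theta_2)-r(\nu),\\
w(f_j)&\ge\nu(F)+j\nu(\theta_2)+(d-j)\nu(\theta_1)-d\,r(\nu)-d\,w([\theta_1,\theta_2]).
\end{align*}
\item[(2)] There are a finite-dimensional space $0\ne J\subset k$ and a positive multiple $b$ of $d$ such that, for every valuation $w$ of $K$,
\[
\max_{\nu|_K=w}g(\nu)=w(J)/b .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The residue field of $\nu$ is transcendental over that of $w$. By the classical description of such extensions \cite{APZ}, over a finite extension of $K$ the valuation $\nu$ extends to the Gauss valuation in some coordinate $\eta_1/\eta_2$. Here $\eta_1,\eta_2$ have degree at most one, and we scale them so that $\nu(\eta_1)=\nu(\eta_2)=0$. Then the value of $\nu$ on a binary form is the least value of its coefficients in the basis $\eta_1,\eta_2$. From $a_\nu(\Omega\wedge d(\eta_1/\eta_2))=A(w)$ we get $r(\nu)=-\nu([\eta_1,\eta_2])$.

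The first inequality in (1) follows by expanding the $\theta_i$ in the basis $\eta$. The second follows by solving for the $\eta_i$ with Cramer's rule and substituting in $f$.

For (2), a basis of $F$ is a tuple of binary forms without common root, so it is semistable for $\mathrm{SL}_2$. Choose an even $e$ such that the invariants of degree $e$ of such tuples define the nullcone. Let $J$ be the space of their values, and put $b=de/2$. By the above,
\[
g(\nu)=\tfrac2d\min\nu(\text{coefficients of $F$ in the basis }\eta)+\nu([\eta_1,\eta_2]),
\]
and the right side is unchanged if $\eta_1,\eta_2$ are multiplied by a common scalar. An invariant of degree $e$ transforms under the change of basis by the factor $[\eta_1,\eta_2]^b$. So $w(J)\ge b\,g(\nu)$, and equality holds exactly if the coefficient tuple, scaled to be primitive, has semistable reduction. By semistable reduction in geometric invariant theory \cite[Lemma 5.3]{Mum}, a basis $\eta$ with this property exists over a finite extension of $K$. Its Gauss valuation attains the maximum.
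\end{proof}

Let $w$ be a prime divisor of $X$. On the prime valuations $\nu$ of $k(z)$ with $\nu|_k=w$, the function $g$ is bounded above and takes values in $\frac1d\ZZ$. Choose one such valuation $\nu_w$ at which $g$ is maximal. For almost all $w$ we can take the Gauss valuation in $z$, for which $g=r=0$, and we do so. By Remark \ref{rNormalize} there are semi-invariant functions $\mu,\rho\in K^*$ such that
\[
g_0(\nu):=g(\nu)-\nu(\mu)/b\qquad\text{and}\qquad r_0(\nu):=r(\nu)+\nu(\rho)
\]
vanish at every $\nu_w$. Put $I=J/\mu$. Then
\begin{equation}\label{fMax}
\max_{\nu|_K=w}g_0(\nu)=w(I)/b
\end{equation}
for all valuations $w$ of $K$. In particular $I\subset\CC[T]$. Its Newton polytope $\Delta_I$ is invariant, and we distinguish two cases according to its size.

\begin{lemma}\label{lLarge}
If $t=t(\Delta_I)\ge b$, then $L$ has a $(2/d)$-adjoint.
\end{lemma}

\begin{proof}
Choose $0\ne s\in I$ and put $\omega=f_*^{-2/d}\mu^{1/b}s^{1/b-1/t}\,\Omega\wedge dz$. Let $\nu$ be a prime valuation of $k(z)$, and put $S=a_\nu(\omega)-\frac2d\nu(L)$. If $\nu$ is trivial on $k$, then $S=1$. Otherwise $\nu|_k=\kappa w$ with $w$ prime and $\kappa$ a positive integer. Then by \eqref{fMax}
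\[
S\ge\kappa A(w)-g_0(\nu)+\left(\tfrac1b-\tfrac1t\right)\kappa\,w(I)\ge\kappa\,\delta_I(w).
\]
By Lemma \ref{lBase} the right side is at least $1$, unless $w$ is a prime divisor of $X$ and $\kappa=1$. In that case $g_0(\nu)\le g_0(\nu_w)=0$ and $w(I)\ge0$, so the middle expression is at least $A(w)=1$.
\end{proof}

From now on assume $t(\Delta_I)<b$. Then $\Delta_I\subset bP$, where $P=P_{v_0}$ for some $v_0\ne0$. For $\theta\in K+Kz$ put $|\theta|_\nu=\nu(\theta)-r_0(\nu)/2$.

\begin{definition}\label{dGood}
A nonzero $\theta\in K+Kz$ is \emph{good}, with \emph{shift} $u\in M_\QQ$, if
\[
|\theta|_\nu+A(w)>\tfrac32g_0(\nu)+\langle u,v\rangle-h_P(v)
\]
for every valuation $\nu$ of $K(z)$ with nontrivial restriction $w$ to $K$ and vector $v$.
\end{definition}

The set of good elements is stable under $\Gamma$ and under multiplication by monomials.

\begin{lemma}\label{lGood}
The good elements span $K+Kz$ over $K$.
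\end{lemma}

\begin{proof}
With $\tau=\rho^{1/2}\mu^{-3/(2b)}$, the condition in Definition \ref{dGood} reads
\begin{equation}\label{fGood}
a_\nu(x^{-u}\theta\,\Omega\wedge dz)>\tfrac3d\,\nu(F)+\nu(\tau)-h_P(v).
\end{equation}
Let $Q$ be a very ample lattice polytope of full dimension in $M_\RR$, and choose $m$ with $\frac{n+1}mQ\subset P$. Let $K_m$ be the function field of the torus with character lattice $\frac1mM$. The polytope $\frac1mQ$ defines a projective compactification $Z$ of this torus and a very ample toric divisor $D_Q$ on $Z$.

Take a smooth projective model $Y$ of $K_m(z)$ with a morphism $\pi\colon Y\to Z$. We may assume that $F$ generates the line bundle of the divisor $D_F=-\sum_E\mathrm{ord}_E(F)E$, and that
\[
D=\tfrac3dD_F-\mathrm{div}(\tau)+\pi^*D_Q
\]
has simple normal crossing support. This $\QQ$-divisor is nef, and it is big because $D_F$ has positive degree on the fibres of $\pi$.

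Put $\mathcal E=\pi_*\mathcal O_Y(K_Y+\lceil D\rceil)$. The Kawamata--Viehweg vanishing theorem, in its absolute and relative forms, gives $H^i(Z,\mathcal E(jD_Q))=0$ for $i>0$ and $j\ge0$. So $\mathcal E(nD_Q)$ is globally generated by Castelnuovo--Mumford regularity; see \cite{Laz} for both results. On the generic fibre of $\pi$ the divisor $D$ is three times the point $z=\infty$. Hence the generic stalk of $\mathcal E$ is $(K_m+K_mz)\,\Omega\wedge dz$.

Since the pair $(Y,\lceil D\rceil-D)$ is klt, the global sections of $\mathcal E(nD_Q)$ are exactly the top forms $\omega$ satisfying
\[
a_\nu(\omega)>\tfrac3d\,\nu(F)+\nu(\tau)+\tfrac{n+1}m\min_{u\in Q}\langle u,v\rangle
\]
for all valuations $\nu$ of $K_m(z)$. This condition is invariant under the abelian group $\mathrm{Gal}(K_m/K)$. So the space of sections is spanned by eigenvectors $x^{-u}\theta\,\Omega\wedge dz$ with $u\in\frac1mM$ and $\theta\in K+Kz$. These satisfy \eqref{fGood}.
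\end{proof}

\begin{lemma}\label{lSmall}
Let $\theta_1,\theta_2$ be good and linearly independent over $K$.
\begin{itemize}
\item[(1)] The function $[\theta_1,\theta_2]/\rho$ is a monomial.
\item[(2)] Write every $f\in F$ as $\sum_jf_j\theta_1^j\theta_2^{d-j}$, and let $\phi\in K^*$ be a greatest common divisor of all the $f_j$ with respect to $\CC[T]$. Then the Newton polytope of each $f_j/\phi$ lies in a translate of $3dP$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varepsilon=[\theta_1,\theta_2]/\rho$ and $\lambda=\mu^{d/(2b)}\rho^{-d/2}$. Lemma \ref{lBinary}(1) can be rewritten as
\begin{align*}
w(\varepsilon)&\ge|\theta_1|_\nu+|\theta_2|_\nu,\\
w(f_j/\lambda)&\ge\tfrac d2\,g_0(\nu)+j\,|\theta_2|_\nu+(d-j)\,|\theta_1|_\nu-d\,w(\varepsilon).
\end{align*}
We apply these inequalities to two kinds of valuations.

If $w$ is a prime divisor of $T$, take for $\nu$ an extension to $K(z)$ of the corresponding $\nu_w$. It is unramified, and $g_0(\nu)=r_0(\nu)=0$. So $|\theta_i|_\nu$ is an integer, and it exceeds $-1$ by Definition \ref{dGood}. Hence $|\theta_i|_\nu\ge0$.

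If $w=v$ is a monomial valuation, take by \eqref{fMax} a $\nu$ with $g_0(\nu)=v(I)/b\ge-h_P(v)$. With $u_i$ the shift of $\theta_i$, we then have
\[
|\theta_i|_\nu\ge\langle u_i,v\rangle-\tfrac52h_P(v).
\]

It follows that $\varepsilon$ is a Laurent polynomial with Newton polytope in $u_1+u_2+5P$. By (C) it is a monomial, which proves (1).

It follows next that each $f_j/\lambda$ has effective divisor on $T$, and that $v(f_j/\lambda)+3d\,h_P(v)$ is bounded below by a linear function of $v$. So $f_j/\lambda$ is a rational power of a Laurent polynomial, with Newton polytope in a translate of $3dP$. The divisor of $\phi/\lambda$ on $T$ is effective too. Newton polytopes add under multiplication, so (2) follows from $f_j/\lambda=(f_j/\phi)(\phi/\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pLine}]
By Lemma \ref{lLarge} we may assume $t(\Delta_I)<b$. By Lemma \ref{lGood} there is a good basis $\theta_1,\theta_2$. By Lemma \ref{lSmall}(1), the coordinates of any good element in this basis are monomials or zero. We claim that the basis can be chosen so that $\Gamma$ acts on $y_1=\theta_1/\theta_2$ through $\mathrm{PGL}_2(\CC)$.

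Suppose first that all good elements lie on the two lines $K\theta_1$ and $K\theta_2$. As $\Gamma$ has odd order, it preserves both lines, so it multiplies $y_1$ by monomials. Since $H^1(\Gamma,M)=0$, it multiplies $y_1$ by constants after $\theta_1$ is replaced by a suitable $x^m\theta_1$.

Otherwise we may multiply $\theta_1$ and $\theta_2$ by monomials so that $\theta_1+\theta_2$ is good too. If $\alpha\theta_1+\beta\theta_2$ is good, then each of $\alpha$, $\beta$ and $\alpha-\beta$ is a monomial or zero by Lemma \ref{lSmall}(1). This forces $(\alpha:\beta)\in\PP^1(\CC)$. So every $\gamma$ carries three distinct $\CC$-points of the line to $\CC$-points, and it acts on $y_1$ by a M\"obius transformation with constant coefficients. The claim is proved.

A subgroup of odd order in $\mathrm{PGL}_2(\CC)$ is cyclic. Hence $\Gamma$ acts by a character on some $y$ obtained from $y_1$ by a constant M\"obius transformation. Let $\widetilde F\subset\CC[T][y]$ be the numerator of $L$. It has degree $d$, and its coefficients are $\Gamma'$-invariant. If $\phi$ is adjusted by a monomial, these coefficients span the same space as the $f_j/\phi$ of Lemma \ref{lSmall}(2).

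Thus the Newton polytope of each $f_j/\phi$ is $\Gamma'$-invariant and lies in some translate $u+3dP$. It then lies in $\gamma u+3dP$ for all $\gamma\in\Gamma'$. Since $P$ is convex and the $\gamma u$ sum to zero, it lies in $3dP$. So the Newton polytope $\Delta$ of $\widetilde F$ satisfies $t(\Delta)\le3d\,h_P(v_0)\le3d$, and Lemma \ref{lProduct} applies.
\end{proof}

\appendix
\section{Ideal classes without short vectors}\label{aClasses}

Here we supply the arithmetic input for Proposition \ref{pAdmissible}. The notation is that of section \ref{sConstruction}, and $q$ is fixed.

\begin{theorem}\label{tClasses}
If $\ell$ is large, there is an ideal $\mathfrak a\subset\mathcal O_B$ prime to $\ell$ for which $N$ satisfies condition \textup{(C)}.
\end{theorem}

The ideals $N_1$ and $\mathfrak aR$ have the same class in $\mathrm{Cl}(R)$, and every class of $\mathcal O_B$ contains an ideal prime to $\ell$. So the theorem follows by comparing the next two lemmas.

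\begin{lemma}\label{lFew}
If \textup{(C)} fails, then the class of $N_1$ belongs to a fixed subset of $\mathrm{Cl}(R)$ with at most $2^{52\ell}$ elements.
\end{lemma}

\begin{proof}
Let $0\ne m\in12(P_v-P_v)\cap M$. We may move $m$ and $v$ independently by $\Gamma$. So we may assume that the restriction $m_1$ of $m$ to $N_1$ and the component $v_1$ of $v$ in $N_1$ are both nonzero.

The vector $v_1$ is the average of $v$ over $\ker\chi$. Hence for $u\in P_v$ the $\ell$ numbers $\langle u,\zeta^iv_1\rangle$ are at least $-1$. Their sum is zero, so the sum of their absolute values is at most $2\ell$. Therefore the integers $a_i=\langle m_1,\zeta^iv_1\rangle$ satisfy
\[
\sum_{i=0}^{\ell-1}|a_i|\le48\ell .
\]
There are at most $2^\ell\binom{49\ell}{\ell}\le2^{50\ell}$ such sequences.

By the trace form we identify $m_1$ with an element of $N_1^{-1}\mathfrak d^{-1}$, where $\mathfrak d=(1-\zeta)^{\ell-2}$ is the different. Then $a_i=\mathrm{Tr}(m_1v_1\zeta^i)$, which gives
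\[
0\ne\xi:=\ell m_1v_1=\sum_ia_i\zeta^{-i}.
\]
Since $\ell\in\mathfrak d$, the integral ideal $v_1N_1^{-1}$ divides $\xi$. For $\ell\ge48$ the norm of $\xi$ is at most $(48\ell)^{\ell-1}\le\ell^{2\ell}$. Every prime ideal of $R$ has norm at least $\ell$. So $\xi$ has at most $2\ell$ prime factors, counted with multiplicity, and at most $2^{2\ell}$ ideal divisors. This leaves at most $2^{52\ell}$ possibilities for the class of $N_1$.
\end{proof}

\begin{lemma}\label{lMany}
The image of $\mathrm{Cl}(\mathcal O_B)\to\mathrm{Cl}(R)$ has at least $\ell^{(1/(4q)+o(1))\ell}$ elements as $\ell\to\infty$.
\end{lemma}

\begin{proof}
As $q$ is odd, $B$ is a CM field, of degree $s=(\ell-1)/q$. The absolute discriminants of $B$ and of its real subfield $B^+$ are $\ell^{s-1}$ and $\ell^{s/2-1}$.

The Brauer--Siegel theorem \cite[Ch.~XVI]{Lang} states that $\log(h\cdot\mathrm{Reg})\sim\frac12\log|\mathrm{disc}|$ in any sequence of normal number fields whose degree is $o(\log|\mathrm{disc}|)$. It applies to $B$ and to $B^+$. Moreover $\mathrm{Reg}_B\le2^{s/2}\,\mathrm{Reg}_{B^+}$ by \cite[Prop.~4.16]{Wash}. Hence
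\[
\log h_B\ge\log(h_B/h_{B^+})\ge\left(\tfrac14+o(1)\right)s\log\ell .
\]
The kernel of $\mathrm{Cl}(\mathcal O_B)\to\mathrm{Cl}(R)$ embeds in $H^1(C,R^*)$. This group is a subquotient of $R^*$ killed by $q$, so its order is at most $q^\ell$.
\end{proof}

\begin{thebibliography}{Bo-Ka}

\bibitem[APZ]{APZ} V. Alexandru, N. Popescu, A. Zaharescu, \emph{A theorem of characterization of residual transcendental extensions of a valuation}, J. Math. Kyoto Univ. 28 (1988).

\bibitem[BBB]{BBB} F. Bogomolov, C. B\"ohning, H.-C. Graf von Bothmer, \emph{Linear bounds for levels of stable rationality}, arXiv:1102.4973.

\bibitem[Bo-Ka]{Bo-Ka} F. Bogomolov, P. Katsylo, \emph{Rationality of some quotient varieties}, Mat. Sb. 126 (1985).

\bibitem[CDK]{CDK} I. Cheltsov, A. Dubouloz, T. Kishimoto, \emph{Toric $G$-solid Fano threefolds}, Selecta Math. 29 (2023), Paper No. 22.

\bibitem[Hac]{Hac} C. Hacon, \emph{A derived category approach to generic vanishing}, J. Reine Angew. Math. 575 (2004).

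\bibitem[Ha-Wa]{Ha-Wa} N. Hara, K. Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[Kat]{Kat} P. Katsylo, \emph{On the birational classification of linear representations}, preprint, Max-Planck-Institut f\"ur Mathematik (1992).

\bibitem[Kr-Ts]{Kr-Ts} A. Kresch, Yu. Tschinkel, \emph{Invariants in equivariant birational geometry}, arXiv:2602.23998.

\bibitem[Lang]{Lang} S. Lang, \emph{Algebraic Number Theory}, 2nd ed., Springer (1994).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer (2004).

\bibitem[Mum]{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[Pukh]{Pukh} A. Pukhlikov, \emph{Birationally Rigid Varieties}, Amer. Math. Soc. (2013).

\bibitem[Re-Yo]{Re-Yo} Z. Reichstein, B. Youssin, \emph{A birational invariant for algebraic group actions}, Pacific J. Math. 204 (2002).

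\bibitem[Salt]{Salt} D. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).

\bibitem[Sark]{Sark} V. Sarkisov, \emph{Birational automorphisms of conic bundles}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

\bibitem[Serre]{Serre} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem[Swan]{Swan} R. Swan, \emph{Invariant rational functions and a problem of Steenrod}, Invent. Math. 7 (1969).

\bibitem[Wash]{Wash} L. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer (1997).

\end{thebibliography}

\end{document}
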